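# Odd Khovanov homology detects infinite exotic families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a surgery formula for the maps that surfaces induce on odd Khovanov homology. It is the analogue of the gauge-theoretic formula for logarithmic transformations. Using it, we construct a knot that bounds infinitely many symplectic surfaces in $B^4$, each isotopic to a complex curve, which are topologically isotopic rel boundary and have pairwise non-diffeomorphic exteriors. In particular, we prove without gauge theory or Floer homology that a compact 4-manifold can have infinitely many smooth structures.

## 1. Introduction

Putyra [P] built a cobordism framework for the odd Khovanov homology of Ozsváth, Rasmussen and Szabó [ORS], and conjectured that it is functorial up to sign. Migdail and Wehrli [MW1] proved this for link cobordisms in $\mathbb R^3\times I$. Write $Kh$ for odd Khovanov homology over $\mathbb Q$. An oriented surface $F\subset B^4$ with boundary $L$ then defines, up to sign, a linear map
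$$\Phi(F)\colon Kh(L)\to\mathbb Q .$$
It is natural to ask whether these maps detect smooth topology that the even theory misses. For 2-knots they record only the order of the first homology of the branched double cover [SVZ]. We show that for surfaces with boundary they detect infinite exotic families.

### Previous results

*Link homology.* Even Khovanov homology detects exotic pairs of surfaces in $B^4$ (Hayden–Sundberg [HS]) and exotic pairs of compact 4-manifolds (Ren–Willis [RW], Nahm [Na]). To my knowledge, no infinite family of mutually exotic compact surfaces or compact 4-manifolds has been detected in this way. Ren and Zhan [RZ] proved that the even theory cannot see rim surgery, the standard source of such families of surfaces.

*Gauge theory and Floer homology.* These methods give infinite exotic families of 4-manifolds [FM, OV], of closed surfaces [FKV, FS], and of surfaces in $B^4$ [JMZ, GHKP].

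*Complex curves.* Hayden [Ha] constructed exotic pairs, and arbitrarily large finite exotic families, of symplectic surfaces and complex curves in $B^4$. He notes that the obstruction of [JMZ] cannot distinguish complex curves. Baykur and Van Horn-Morris [BV] found infinite families of complex curves with the same boundary, but these are topologically distinct.

### Results

Let $F\subset B^4$ be a smooth, oriented, properly embedded surface. Suppose that an embedded $S^1\times B^3\subset \operatorname{int}B^4$ meets $F$ in $S^1\times T$, for a tangle $T$. Replacing $T$ by another tangle gives a new surface. For rational tangles this is the surgery of Finashin, Kreck and Viro [FKV]. For knotted arcs it is the rim surgery of Fintushel and Stern [FS].

**Theorem A.** *Assume that $S^1\times\{\mathrm{pt}\}$, for $\mathrm{pt}\in\partial B^3\setminus T$, has even linking number with $F$.*

(a) *Suppose $T$ has four endpoints, and let $F_{p/q}$ be obtained by inserting the rational tangle of slope $p/q$. There are linear maps $u,v\colon Kh(\partial F)\to\mathbb Q$, independent of the slope, such that*
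$$\Phi(F_{p/q})=\pm(pu+qv)$$
*whenever the orientation of $F$ outside $S^1\times B^3$ extends over $F_{p/q}$.*

(b) *Suppose $T$ is an unknotted arc, and let $F_J$ be obtained by tying a knot $J$ in it. Then $\Phi(F_J)=\pm\det(J)\,\Phi(F)$.*

Part (a) is the counterpart of the formula of Morgan, Mrowka and Szabó [MMS]. In the even theory, changing crossings of $T$ has no effect on the map, up to sign [GLW, RZ].

**Theorem B.** *For every $g\ge2$ there are a transverse knot $K\subset S^3$, with hyperbolic complement, and connected symplectic surfaces $F_1,F_2,\dots\subset B^4$ of genus $g$ with boundary $K$, such that:*

1. *each $F_n$ is smoothly isotopic, allowing the boundary to move, to a properly embedded complex curve;*
2. *$\pi_1(B^4\setminus F_n)\cong\mathbb Z$, and the $F_n$ are all topologically isotopic rel boundary;*
3. *the maps $\Phi(F_n)$ are pairwise linearly independent;*
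4. *the exteriors of the $F_n$ are homeomorphic and pairwise non-diffeomorphic.*

**Corollary C.** *Odd Khovanov homology detects infinitely many smooth structures on a compact oriented 4-manifold with $\pi_1=\mathbb Z$ and $b_2=4$.*

As far as I know, an infinite exotic family of complex curves in $B^4$ was not previously available by any method. In Corollary C the novelty is that no gauge theory or Floer homology is used. The manifolds have boundary and are not simply connected, and I make no claim about the closed or simply connected cases.

The examples come from twisting two parallel conics around each other and then attaching bands tied in topologically slice knots. The bands undo the twisting topologically. Ng's Thurston–Bennequin bound shows that they lose none of the relevant homology.

Several ideas come from earlier work. The movie in Lemma 3.2 is that of Grigsby, Licata and Wehrli [GLW]. A Hecke algebra action on the odd homology of even-framed cables was announced in [MW1], and Section 3 proves the version of that idea needed here. The knotted bands are modelled on the knotted 2-handles in the exotic Stein fillings of Akbulut and Yasui [AY].

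## 2. Background

For a diagram $D$, let $C(D)$ be its integral odd complex without global grading shifts, and let $H(D)$ be its rational homology. We write $i$ for the homological degree and $j$ for the quantum degree. Passing from $H(D)$ to $Kh(L)$ increases $j-i$ by the writhe of $D$.

The map $\Phi$ of a cobordism is the composite of the elementary chain maps of a movie ([P, §§7, 12], [MW1]). Orientations enter only through the grading shifts. We use the following facts.

**(F1)** [MW1] Orientable cobordisms in $\mathbb R^3\times I$ that are isotopic rel boundary induce the same map up to sign. The map of an oriented cobordism $Z$ has bidegree $(0,\chi(Z))$.

**(F2)** [ORS, P] The odd TQFT assigns a map to each cobordism between collections of circles. Up to sign, this map depends only on the diffeomorphism type of the cobordism rel boundary. It has degree $\chi$, and it vanishes if there is a closed component.

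**(F3)** If $D_0,D_1$ are the smoothings of $D$ at a crossing, then $C(D)$ is the cone of the saddle map $C(D_0)\to C(D_1)$. This defines the saddle map. The chain map of a birth, a death, a planar isotopy or a change of sign assignment is, at each vertex of the cube, $\pm$ the corresponding TQFT map. This property determines such a chain map up to a global sign, because the cube is connected and its edge maps are nonzero.

**(F4)** [P, §7] Call a map *local* in a disk $U$ if it preserves the smoothing of every crossing outside $U$, and each of its matrix entries is an integer combination of maps of cobordisms that are products outside $U\times I$. The Reidemeister maps, their homotopy inverses and the homotopies are local in the disk of the move.

For Reidemeister II, call the two smoothings of a crossing between two parallel strands *straight* and *turnback*. The map creating two crossings has two components. One is $\pm\mathrm{id}$, into the subquotient where both smoothings are straight. The other is $\pm\,\mathrm{birth}\circ\mathrm{saddle}$, into the subquotient where both are turnbacks. The map removing the crossings is $\pm\mathrm{id}$ and $\pm\,\mathrm{saddle}\circ\mathrm{death}$ on these subquotients, and is zero on the other two.

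**(F5)** [MW2, Theorems 2, 4, 5] For an edge $e$ of a diagram, let $x_e$ be the dot map. At each vertex it is $\pm$ multiplication by the generator of the circle containing $e$. Attach a tube to the identity cobordism along an arc from an edge $a$ to an edge $b$. The resulting map is
$$\pm\bigl(-x_a+2x_{e_1}-2x_{e_2}+\dots+(-1)^{r-1}2x_{e_r}+(-1)^r x_b\bigr).$$
Here $e_1,\dots,e_r$ are the edges that the arc passes over, or those it passes under, according to the sign convention of the theory.

**(F6)** Put $\kappa(L)=\min\{j-i: Kh^{i,j}(L)\neq0\}$. Then $\kappa(L)\ge tb(\Lambda)$ for every Legendrian representative $\Lambda$ of $L$.

Ng [Ng] proved this bound for integral even homology. By universal coefficients it holds over $\mathbb F_2$, where the two theories agree. It therefore holds for rational odd homology.

**Surfaces in the ball.** Fix $\infty\in S^3\setminus\partial F$ and identify $B^4\setminus\{\infty\}$ with $\mathbb R^3\times[0,\infty)$. Reading inwards, $F$ is a cobordism from $\partial F$ to the empty link. Any other collar of $\mathbb R^3$ containing $F$ gives an isotopic cobordism, because a self-embedding of the half-space fixing its boundary is isotopic rel boundary to the identity. Hence $\pm\Phi(F)$ is invariant under every diffeomorphism of $B^4$ that is the identity on $S^3$.

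## 3. The surgery formula

Fix a link $L'$ and a disjoint solid torus $V=S^1\times\mathbb D$ in $\mathbb R^3$. Mark points $p_1,\dots,p_n$ in order on a diameter of $\mathbb D$, and let $\delta_i$ be the segment from $p_i$ to $p_{i+1}$. Put
$$L_n=L'\cup\bigl(S^1\times\{p_1,\dots,p_n\}\bigr).$$
An $(m,n)$-tangle $T\subset\mathbb D\times I$ gives an orientable cobordism $(L'\times I)\cup(S^1\times T)$. Denote its map by
$$\Psi(T)\colon H(L_m)\to H(L_n).$$
By (F1), up to sign, $\Psi$ is invariant under isotopy and respects composition. Let $\sigma_i$ be the braid generators and $e_i$ the cup-cap tangles.

We first show that a Reidemeister III map is compatible with smoothing the crossing that is passed.

**Lemma 3.1.** *Let $D\to D'$ be a Reidemeister III move in which a strand $\ell$ passes over or under a crossing $m$. Its map is homotopic to a local map that is triangular for the cone decompositions at $m$. The diagonal entries are, up to sign, the maps obtained by moving $\ell$ across the smoothed crossing: a planar isotopy for one smoothing, and two Reidemeister II moves for the other.*

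*Proof.* Let $U$ be the disk of the move. For one smoothing of $m$, the strand $\ell$ crosses two different arcs, and the diagrams before and after the move are planar isotopic. Call this diagram $P$. For the other smoothing, a Reidemeister II move turns each of the two diagrams into the same diagram $Q$, which has no crossings in $U$.

In the cone $C(D)$, use the Reidemeister II equivalence to replace the corresponding term by $C(Q)$. This gives a cone $M$, equal as a group to $C(P)\oplus C(Q)$, and local homotopy equivalences
$$r\colon C(D)\to M,\qquad \iota\colon M\to C(D)$$
(compare [P, Lemma 7.8]). Both are triangular, with the identity and a Reidemeister II map on the diagonal. Define $M',r',\iota'$ from $D'$ in the same way.

Fix the smoothings outside $U$. Then $M$ has five summands, one for each crossingless matching of the six endpoints on $\partial U$. Four come from $P$ and one from $Q$. The quantum shift minus the homological degree is the same for all five, and $M'$ has the same summands with the same shifts.

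A cobordism $S\subset U\times I$ between two matchings has degree $\chi(S)-3$. If $S$ has no closed component, this degree is at most $0$. Equality holds only if the matchings agree and $S$ consists of three disks. By (F2), a local map $M\to M'$ of bidegree $(0,0)$ is therefore an integer multiple of the identity on each summand. A local homotopy would need entries of degree $+1$, so it is zero.

Let $f$ be the Reidemeister III map. Then $r'f\iota$ is a local homotopy equivalence, hence an isomorphism, hence $\pm1$ on each summand. By (F3), it is $\pm$ the standard identification on each of $C(P)$ and $C(Q)$. The map $\iota'(r'f\iota)r$ is homotopic to $f$ and has the required form. ∎

**Lemma 3.2.** *For some choice of signs, $\Psi(\sigma_i)=\pm\mathrm{id}\pm\Psi(e_i)$.*

*Proof.* Choose a diagram in which the annulus $S^1\times\delta_i$ is a thin flat band, using kinks to realise the framing. The cobordism $S^1\times\sigma_i$ rotates $\delta_i$ through the angle $\pi$ over all points of $S^1$ at once. Up to isotopy, we may instead rotate over a short interval and then let that interval grow. This gives the following movie:

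- create two crossings $m$ and $s$ in the band by a Reidemeister II move;
- keep $s$ fixed and move $m$ once around the band, by planar isotopies and Reidemeister III moves;
- cancel $m$ against $s$.

Use the maps of Lemma 3.1 for the middle stage. Their composite preserves the smoothing of $s$ and never lowers that of $m$. By (F4), the first map lands in the states $(m,s)=(0,1)$ and $(1,0)$, and the last map vanishes on $(0,0)$ and $(1,1)$. So only diagonal entries contribute, and the total map is a sum of two terms.

In one term both smoothings are straight, and the term is $\pm\mathrm{id}$.

In the other both are turnbacks, and the term is $\pm$ the map of the following movie. A saddle cuts the annulus into a strip, and a second strip is born in the gap. The second strip grows around the annulus while the first shrinks and dies. Finally a saddle closes the second strip into an annulus. At each moment the moving part of the link is the boundary of the strips.

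The two strips sweep out disjoint collars of the two boundary circles of $S^1\times I$, multiplied by $\delta_i$. Straightening these collars is an isotopy to $S^1\times e_i$. ∎

For the rest of this section, assume that $S^1\times\{\mathrm{pt}\}$ has even linking number with $L_n$. This condition depends only on the parity of $n$, and we consider only tangles of that parity.

**Lemma 3.3.** *If $T$ contains a split unknotted circle, then $\Psi(T)=0$.*

*Proof.* The circle sweeps out a torus, which bounds a thin solid torus disjoint from the rest of the cobordism. It is thus a small sphere with a tube attached along $S^1\times\{\mathrm{pt}\}$. So $\Psi(T)$ has a factor consisting of the birth of a small circle $O$, a tube from $O$ to itself, and the death of $O$.

In (F5), the number $r$ is congruent mod 2 to the linking number, so it is even. The two terms $x_O$ therefore cancel. Each remaining term has its dot away from $O$, and vanishes because an undotted sphere evaluates to zero. ∎

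By Lemma 3.2 we can choose $E_i=\pm\Psi(e_i)$ so that $\Psi(\sigma_i)=\pm(1+E_i)$.

**Lemma 3.4.** *These operators satisfy*
$$E_i^2=0,\qquad E_iE_{i\pm1}E_i=-E_i,\qquad E_iE_k=E_kE_i\quad(|i-k|>1).$$

*Proof.* The first relation follows from Lemma 3.3.

Let $|i-k|>1$. Isotopy gives $E_iE_k=\pm E_kE_i$ and
$$(1+E_i)(1+E_k)=\pm(1+E_k)(1+E_i).$$
Both products are unipotent, so the last sign is $+$. Hence $E_i$ and $E_k$ commute.

Now put $E=E_i$ and $E'=E_{i\pm1}$. Isotopy gives $EE'E=\varepsilon E$ and $E'EE'=\varepsilon'E'$ for some signs $\varepsilon,\varepsilon'$. We may assume $E\ne0$. Then $EE'\neq 0$, and evaluating $EE'EE'$ in two ways shows that $\varepsilon=\varepsilon'$. The braid relation reads
$$(1+E)(1+E')(1+E)=\pm(1+E')(1+E)(1+E').$$
Multiplying by $E$ on both the left and the right gives $\varepsilon E=\pm(2+\varepsilon)\varepsilon E$. Hence $\varepsilon=-1$. ∎

**Proof of Theorem A.** Every circle in $\mathbb R^3\times(0,\infty)$ is isotopic to an unknot in a level. Both classes of normal framings arise from framings within that level. So after an ambient isotopy, $S^1\times B^3=V\times[t_0,t_1]$.

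Squeeze the tangle into a thin slab around a level that is regular for the rest of $F$. The map of each surface in the theorem then factors as
$$\pm\Phi(F^{\rm in})\circ\Psi(T)\circ\Phi(F^{\rm out}),$$
where $F^{\rm in}$ and $F^{\rm out}$ do not depend on the inserted tangle $T$. The linking hypothesis is the one imposed above. It remains to compute $\Psi(T)$.

(a) Put all four endpoints on the initial face. Let $R_{1/0}$ consist of two caps parallel to $\delta_1$ and $\delta_3$. Every rational tangle is obtained from $R_{1/0}$ by precomposing with a word in $\sigma_1^{\pm1},\sigma_2^{\pm1}$. Rational tangles are classified by primitive vectors $\pm(p,q)$, on which the generators act by
$$\sigma_1\colon(p,q)\mapsto(p-q,\,q),\qquad \sigma_2\colon(p,q)\mapsto(p,\,p+q).\tag{1}$$

Put $u=\Psi(R_{1/0})$ and $v=uE_2$. Lemma 3.3 gives $uE_1=0$ and $vE_2=0$. Isotopy gives $vE_1=\pm u$. Since $vE_1E_2=uE_2E_1E_2=-v$, we obtain
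$$uE_1=0,\qquad vE_1=-u,\qquad uE_2=v,\qquad vE_2=0.\tag{2}$$
Right multiplication by $1+E_i$ therefore acts on $pu+qv$ by the rule (1). Hence $\Psi(R_{p/q})=\pm(pu+qv)$. Composing with the two fixed maps proves (a).

(b) Write the knotted arc in plat form $T_J=\mathrm{cap}\circ\beta\circ\mathrm{cup}$. Here $\beta$ is a braid on $2m+1$ strands and $\mathrm{cup}\circ\mathrm{cap}=e_2e_4\cdots e_{2m}=:e$.

By Lemma 3.4, the assignment $e_i\mapsto\sqrt{-1}\,E_i$ defines a complex representation of the Temperley–Lieb algebra with loop value $0$. The element $1-\sqrt{-1}\,e_i$ acts as $\pm\Psi(\sigma_i)$. Up to a root of unity, this element is the Kauffman bracket of $\sigma_i$ at $A^2=\sqrt{-1}$. In the algebra we therefore have $e\beta e=c\,e$, where $|c|=|V_J(-1)|=\det J$.

By zigzag isotopies, $\Psi(\mathrm{cup})$ has a left inverse and $\Psi(\mathrm{cap})$ has a right inverse. So $\Psi(T_J)$ is a scalar of absolute value $\det J$. This scalar is rational, so it equals $\pm\det J$. ∎

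## 4. Bands that lose no information

We build surfaces outwards from the centre of the ball, so their maps point inwards. All bands respect orientations.

Suppose $\kappa(L)\ge s$. Call an oriented cobordism $Z$ from $L^+$ to $L$ **$s$-good** if $\kappa(L^+)\ge s-\chi(Z)$ and
$$\Phi(Z)\colon Kh^{0,\,s-\chi(Z)}(L^+)\to Kh^{0,s}(L)$$
is onto. Adding an $(s-\chi(Z))$-good cobordism on the outside of an $s$-good cobordism $Z$ gives an $s$-good cobordism. Adding a split disk to $L\times I$ is $s$-good.

**Lemma 4.1.** *Suppose $\kappa(L)\ge s$. Let $L^+$ be obtained from $L$ by attaching a band. Let $L^-$ be obtained using the same band with one additional right-handed full twist. Then*
$$\kappa(L^+)\ge\min\{\kappa(L^-)+2,\ s+1\}.\tag{3}$$
*If $\kappa(L^-)\ge s-1$, the band cobordism from $L^+$ to $L$ is $s$-good.*

*Proof.* Let $D$ be a diagram of $L^+$, of writhe $w$, in which part of the band is a flat strip. Cutting the strip gives a diagram $D_\infty$ of $L$, also of writhe $w$. Let $D'$ and $D''$ be obtained by inserting one and two right-handed half twists in the strip.

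The edges of the strip are oppositely oriented, so $D''$ is a diagram of $L^-$ of writhe $w-2$. The 0- and 1-smoothings of the new crossing of $D'$ are $D$ and $D_\infty$. Those of a new crossing of $D''$ are $D'$ and a diagram $D'_\infty$ of $L$ of writhe $w-1$.

For each of these diagrams, let $H^d$ be the part of its homology with $j-i+w=d$. By (F3) there are exact sequences
$$H^d(D'')\to H^d(D')\to H^{d-1}(D'_\infty),$$
$$H^d(D')\to H^d(D)\xrightarrow{\ \rm saddle\ } H^{d-1}(D_\infty)\to H^{d-1}(D').$$
Now $H^d(D'')=0$ for $d<\kappa(L^-)+2$, and $H^{d-1}(D'_\infty)=0$ for $d<s+2$. The first sequence gives
$$H^d(D')=0\qquad\text{for } d<\min\{\kappa(L^-)+2,\ s+2\}.$$
The second sequence then gives (3). If $\kappa(L^-)\ge s-1$, then $H^s(D')=0$, so the saddle maps $H^{s+1}(D)$ onto $H^s(D_\infty)$. ∎

Let $W$ be the positive untwisted Whitehead double of the right-handed trefoil. It has Alexander polynomial $1$, so it is topologically slice [FQ, 11.7B]. The Legendrian Whitehead double of a trefoil with $tb=0$ represents $W$ with $tb=1$. The $N$-fold connected sum $W_N$ is therefore topologically slice and has a Legendrian representative with $tb=2N-1$.

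For a band $\beta$, let $\beta^k$ be $\beta$ with $k$ left-handed full twists added. Let $\beta[N]$ be $\beta$ with $W_N$ tied into it inside a small ball, with the zero framing.

**Proposition 4.2.** *Let $L$ be a positively transverse link with $\kappa(L)\ge s$, and let $\beta$ be a band. For all sufficiently large $k$ and $N$, the cobordisms attaching $\beta^k$ and $\beta[N]$ are $s$-good. They are also realised by symplectic cobordisms in the symplectization of $S^3$, with inner end $L$ and transverse outer end.*

*Proof. Goodness.* By (3), each left-handed twist raises the lower bound for $\kappa$ by $2$, until it reaches $s+1$. Lemma 4.1 therefore applies to $\beta^k$ for large $k$.

For $\beta[N]$, choose a Legendrian front of the link obtained by attaching $\beta$, in which part of $\beta$ is a flat horizontal strip. Let $t$ be its Thurston–Bennequin number. Replace the strip by two parallel copies of a long front for $W_N$, where $W_N$ has $tb=2N-1$. The result represents the attachment of $\beta[N]$ with $2N$ extra right-handed full twists.

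Its Thurston–Bennequin number is still $t$, because the two copies are oppositely oriented. Indeed, each crossing of the long front gives four crossings whose signs sum to zero, and each cusp gives two cusps and one positive crossing.

By (F6) this link has $\kappa\ge t$. Apply (3) $2N-1$ times. The link obtained from $\beta[N]$ with one extra right-handed twist then has
$$\kappa\ge\min\{t+2(2N-1),\ s+1\}.$$
For large $N$ this is at least $s-1$, and Lemma 4.1 applies.

*Symplectic realisation.* Three moves are known to give symplectic cobordisms: a transverse isotopy, the birth of a standard transverse unknot, and the insertion of a positive crossing between adjacent parallel strands in a Darboux chart ([Ha, Lemma 3.2 and Remark 3.3], [EG, §2]).

Make the core of $\beta$ a Legendrian arc $\alpha$. A neighbourhood of $\alpha$ is contactomorphic to a neighbourhood of a segment of the $x$-axis in $(\mathbb R^3,\,dz-y\,dx)$. After a small transverse isotopy, $L$ is parallel to the $z$-axis near the ends of $\alpha$. The contactomorphisms $(x,y,z)\mapsto(x,\epsilon y,\epsilon z)$ shrink the positive-crossing move between these two lines into the neighbourhood.

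We obtain a symplectic band along $\alpha$ whose twisting relative to the contact planes is fixed by the model. It is isotopic to $\beta^{k_0}$ for some $k_0\in\mathbb Z$.

Each stabilisation of $\alpha$ adds one left-handed twist, which realises $\beta^k$ for all $k\ge k_0$. Legendrian connected sum with $W_N$ ties in that knot and adds $2N$ right-handed twists. If $2N\ge k_0$, further stabilisations then realise $\beta[N]$. ∎

The next lemma will let us control diffeomorphisms that move the boundary.

**Lemma 4.3.** *Let $K_0$ be a knot and $O$ a split unknot. There is a band $\gamma$ from $K_0$ to $O$ such that attaching $\gamma^k$ gives a hyperbolic knot for all large $k$. Its core can be chosen homotopic rel endpoints, in the link exterior, to an arc that crosses a splitting sphere once.*

*Proof.* A compact orientable 3-manifold is *excellent* if it is Haken, boundary-irreducible, atoroidal, anannular and not a ball. By Myers [My, Theorem 1.1], the given arc is homotopic rel endpoints to an arc whose exterior $Y$ in the link exterior is excellent. Let $\gamma$ be a band along this arc, let $K_1$ be the band sum, and let $c$ be a small circle around the band.

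The disk bounded by $c$ gives a pair of pants in the exterior of $K_1\cup c$. Cutting along it gives $Y$, and its two copies form a pants decomposition of the genus-two surface $\partial Y$. These copies and the complementary annuli are therefore incompressible in $Y$.

Myers's gluing lemma [My, Lemma 2.1] says that, under these conditions, gluing an excellent manifold along surfaces of negative Euler characteristic gives an excellent manifold. Thus $K_1\cup c$ is hyperbolic by Thurston's theorem. Twisting $\gamma$ is Dehn filling on $c$, so the hyperbolic Dehn surgery theorem finishes the proof. ∎

## 5. Proof of Theorem B

### Step 1. Twisted pairs of conics

Let $S^1$ act on $B^4\subset\mathbb C^2$ by $(z,w)\mapsto(e^{it}z,e^{-it}w)$. The orbit map is
$$\rho=(2zw,\ \mu)\colon B^4\to B^3\subset\mathbb C\times\mathbb R,\qquad \mu=|z|^2-|w|^2 .$$
The orbits in $S^3$ are unknots with pairwise linking number $-1$.

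For a tangle $R\subset B^3\setminus\{0\}$, put $A_R=\rho^{-1}(R)$. A generic isotopy of tangles misses $0$, so the isotopy class of $A_R$ depends only on that of $R$ in $B^3$.

The standard Liouville and symplectic forms satisfy
$$\lambda(\partial_t)=\tfrac12\mu,\qquad \omega(\,\cdot\,,\partial_t)=\tfrac12\,d\mu .$$
Suppose each strand of $R$ runs from the southern to the northern hemisphere, with $d\mu>0$ along it. Then $A_R$ is symplectic and its boundary is positively transverse.

Fix two southern and two northern endpoints. Let $R_n$ be such a two-strand braid with $n$ full twists, radial near $\partial B^3$. The $R_n$ are distinct rational tangles that pair the endpoints in the same way. The symplectic surfaces $A_{R_n}$ all have the same transverse boundary $L$.

Choose a disk $\mathbb D\subset S^2$ with the four endpoints $p_1,\dots,p_4$ on a diameter. Arrange that $p_1,p_3$ are southern and that $R_0$ is parallel to $\delta_1\cup\delta_3$. Put $V=\rho^{-1}(\mathbb D)=S^1\times\mathbb D$. Then $L=S^1\times\{p_1,\dots,p_4\}$, with alternating orientations.

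Pushing tangles into a collar of $\mathbb D$ puts us in the setting of Section 3, with $L'=\emptyset$. The linking hypothesis holds because $L$ has four components. Thus
$$\Phi(A_{R_{p/q}})=\pm(pu+qv).\tag{4}$$
The pairing of the endpoints corresponds to $(p,q)$ mod 2. Since $R_0=R_{1/0}$, each $R_n$ has $p$ odd and $q$ even.

### Step 2. The maps $u$ and $v$ are independent

The surface $A_{R_0}$ consists of the two annuli $S^1\times\delta_1$ and $S^1\times\delta_3$, pushed into the ball. Each has one left-handed full twist. We build it from two disks by attaching two bands.

The two disks give a nonzero functional on $Kh^{0,-2}$ of the two-component unlink, which has $\kappa=-2$.

For the first band, the link $L^-$ of Lemma 4.1 is the three-component unlink, which has $\kappa=-3$. So this band is $(-2)$-good.

The second band produces $L$. This link is the Legendrian 4-copy of the unknot with $tb=-1$, alternately oriented, so its total $tb$ is $0$. Adding two crossings between the last two strands of its front gives a front for $L^-$ with $tb=-2$. By (F6) and Lemma 4.1, the second band is $(-1)$-good.

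It follows that $\kappa(L)\ge0$ and $u\ne0$. If $au+bv=0$, multiplying by $E_1$ and using (2) gives $b=0$, and then $a=0$. So $u$ and $v$ are linearly independent. Both are maps of pairs of annuli oriented compatibly with $L$, so both are supported on $Kh^{0,0}(L)$.

### Step 3. The surfaces, and properties 1 and 3

Choose disjoint short intervals $I_1,I_2,I_3\subset S^1$. Let $\beta_i=I_i\times\delta_i$, and call these the *flat* bands. Starting from $L$, build a cobordism $Z$ outwards:

1. Attach $\beta_1[N_1]$, $\beta_2[N_2]$ and $\beta_3[N_3]$. The outer boundary is now a knot.
2. Attach $2g-4$ further bands, each with many left-handed twists, so that the outer boundary is again a knot $K_0$.
3. Add a split disk bounded by $O$, and attach the band $\gamma^k$ of Lemma 4.3.

Choose the parameters one after another, each large enough for Proposition 4.2, and the last also large enough for Lemma 4.3. Then $Z$ is $0$-good and symplectic, and its outer boundary $K$ is a hyperbolic transverse knot. Put
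$$F_n=Z\cup A_{R_n}.$$
After rescaling the ball, $F_n$ is a connected symplectic surface in $B^4$ with boundary $K$. Its Euler characteristic is $1-2g$, so it has genus $g$.

By Boileau–Orevkov [BO], a symplectic surface in $B^4$ with positively transverse boundary is quasipositive. By Rudolph [Ru], it is therefore isotopic to a complex curve. This proves property 1.

The map $\Phi(Z)$ is onto $Kh^{0,0}(L)$, so $u\,\Phi(Z)$ and $v\,\Phi(Z)$ are linearly independent. By (4),
$$\Phi(F_n)=\pm\bigl(p\,u\,\Phi(Z)+q\,v\,\Phi(Z)\bigr),$$
where $p/q$ is the slope of $R_n$. These slopes are distinct, which proves property 3.

### Step 4. The fundamental group

A rational tangle is parallel into the boundary sphere. So $A_{R_n}$ is isotopic to a surface pushed in from $S^3$, and $\pi_1(S^3\setminus L)$ surjects onto $\pi_1(B^4\setminus A_{R_n})$.

The link group is generated by the standard meridians $x_1,\dots,x_4$ in a disk $\{\theta\}\times\mathbb D$, since the orbit class equals $(x_1x_2x_3x_4)^{\pm1}$.

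Attaching a band adds a relation that depends only on the homotopy class of its core. For $\beta_i[N_i]$ the relation is $x_ix_{i+1}=1$. After stage 1 the group is therefore cyclic, and stage 2 keeps it cyclic. Stage 3 adds one generator and, by the choice of $\gamma$, identifies it with an existing meridian.

Since $H_1(B^4\setminus F_n)=\mathbb Z$, the group is $\mathbb Z$.

### Step 5. The topological isotopy

Let $Z_{\rm flat}$ be the cobordism attaching the three flat bands to $L$.

**Claim 1.** *The surfaces $Z_{\rm flat}\cup A_{R_n}$ are all smoothly isotopic rel boundary.*

Suppose $p$ is odd and $q\ne0$ is even. One of the moves $(p,q)\mapsto(p\pm2q,q)$ and $(p,q)\mapsto(p,q\pm2p)$ decreases $|p|+|q|$. By (1), each $R_n$ is therefore obtained from $R_0$ by a word in $\sigma_1^{\pm2}$ and $\sigma_2^{\pm2}$. The flat bands can be attached in any order. So it suffices to show that attaching $\beta_i$ outside $S^1\times\sigma_i^{\pm2}$ gives the same cobordism, up to isotopy, as attaching $\beta_i$ alone.

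Let $\mathbb D_i$ be a disk around $\delta_i$ containing no other marked point. The cobordism $S^1\times\sigma_i^{\pm2}$ is the trace on $L$ of an isotopy $h_t$ that rotates $\mathbb D_i$ through a full turn. The map $h_1$ fixes $L\cup\beta_i$ pointwise. We can therefore slide the saddle through the trace, attaching $\beta_i$ first and applying $h_t$ afterwards.

After the band move, the only moving component is the boundary of the disk $\overline{S^1\setminus I_i}\times\delta_i$. It moves within a ball disjoint from the other components. Shrinking the disk turns this motion into the rotation of a small round circle about a diameter. That loop of oriented circles is null-homotopic, because the oriented great circles of a sphere form a copy of $S^2$. Its trace is thus isotopic rel boundary to the product, which proves Claim 1.

**Claim 2.** *Stage 1 of $Z$ is topologically isotopic rel boundary to $Z_{\rm flat}$ with a locally flat concordance added on the outside.*

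Since $W_{N_i}$ is topologically slice, the core of $\beta_i$ is concordant to the core of $\beta_i[N_i]$. The concordance is locally flat and is a product outside the small ball in which the knot is tied. It has a normal bundle [FQ, §9.3], and it preserves the zero framing.

Let $\mathcal N$ be a thin neighbourhood of $L\cup\beta_1\cup\beta_2\cup\beta_3$. Thickening the three concordances gives a topological embedding
$$\varphi\colon\mathcal N\times[0,1]\to S^3\times[0,1].$$
It is the identity near level $0$ and on $L\times[0,1]$. Near level $1$ it is a smooth product embedding that carries each $\beta_i$ to $\beta_i[N_i]$.

Regard $Z_{\rm flat}$ as a surface in $\mathcal N\times[0,1]$, with $L$ at level $0$. If its saddles are placed near level $1$, then $\varphi(Z_{\rm flat})$ is stage 1 of $Z$. If they are placed near level $0$, then $\varphi(Z_{\rm flat})$ is $Z_{\rm flat}$ followed by a concordance. Sliding the saddles is a compactly supported ambient isotopy of the interior of $\mathcal N\times[0,1]$. Conjugating it by $\varphi$ proves Claim 2.

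Neither this concordance nor the rest of $Z$ depends on $n$. The two claims therefore show that the $F_n$ are topologically isotopic rel boundary. This completes property 2.

### Step 6. The exteriors

Let $X_n$ be the exterior of $F_n$. The $X_n$ are homeomorphic, by Step 5 and the uniqueness of normal bundles [FQ, §9.3].

The boundary of $X_n$ is the union of the exterior of $K$ and $F_n\times S^1$ along an incompressible torus. The first piece is hyperbolic. The second is Seifert fibred, with a fibration that is unique up to isotopy. So this is the JSJ decomposition of $\partial X_n$.

Any diffeomorphism $X_n\to X_m$ can therefore be isotoped to preserve the two pieces and the fibration. Since $\mathrm{Diff}(S^1)\simeq O(2)$, we may assume it is linear on the fibres. It then extends over the normal disk bundles to a diffeomorphism of pairs $(B^4,F_n)\to(B^4,F_m)$.

The group $G=\pi_0\mathrm{Diff}(S^3,K)$ is finite, because $K$ is hyperbolic. Suppose that more than $|G|$ of the $X_n$ were diffeomorphic. Choose diffeomorphisms of pairs from one of the corresponding $(B^4,F_n)$ to each of them. Two of these restrict to the same element of $G$.

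So for some $m\ne n$ there is a diffeomorphism $(B^4,F_n)\to(B^4,F_m)$ whose restriction to $(S^3,K)$ is isotopic to the identity through diffeomorphisms of the pair. After modifying it in a collar, it is the identity on $S^3$. By Section 2, $\Phi(F_n)=\pm\Phi(F_m)$, which contradicts property 3.

Each diffeomorphism type thus occurs at most $|G|$ times among the $X_n$. Passing to a subsequence proves property 4, and with it Theorem B. ∎

Corollary C is the case $g=2$, since $b_2(X_n)=2g$ by Alexander duality.
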